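# Transverse Structure Factors of the Large-Spin XXZ-Model in a Uniform Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the transverse structure factor of the spin-$S$ XXZ ring at momentum $\pi$, with and without a uniform field. For the isotropic chain with large $S$ we prove that a fixed field below $1/\sqrt3$ of saturation increases it by a positive power of the ring size.

## I. INTRODUCTION

Consider spins of length $S$ on a ring with an even number $N$ of sites and Hamiltonian:

$$H=2\sum_{x}\big[S_1(x)S_1(x+1)+S_2(x)S_2(x+1)+\Delta S_3(x)S_3(x+1)\big]-2h\sum_xS_3(x).\tag{1.1}$$

Here $\Delta=\cos\gamma$ with $0\le\gamma<\pi$. We measure the field in units of its saturation value, $z=h/[2S(1+\Delta)]$. In a groundstate with definite total $S_3$, the transverse correlator and the structure factor at $p=\pi$ are:

$$G(r)=2(-1)^r\langle S_1(0)S_1(r)\rangle\ge0,\qquad \mathbf S_1(h,N)=2\sum_{r=0}^{N-1}G(r).$$

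Karbach, Mütter and Schmidt [1] found on rings with $S=1/2$ and $N\le28$ that a weak field makes $\mathbf S_1$ grow faster with $N$, even for $\gamma=0$. They suggested that a logarithm turns into a power. For $S=1/2$ the Bethe ansatz predicts this power [2], and the asymptotics of individual form factors is known [3]. Power-law bounds at zero field have been proved in Ref. 4.

For $S\ge1$ the chain (1.1) is not Bethe-solvable. At zero field the isotropic chain is expected to be gapped for integer $S$, which has recently been proved for $S=1$ [5]. The magnetized chain has been treated by field theory and numerically [6]. The field destroys reflection positivity, and we know of no proof that $\mathbf S_1$ diverges for any of these isotropic chains in a field.

In this paper we prove the strengthening effect, with a power-law gain, for all sufficiently large spins. Define:

$$\eta_h=\frac{\cos(\gamma/2)}{\pi S\sqrt{1-z^2}},\qquad \eta_0=\frac{\sqrt{3/2}}{\pi\sqrt{S(S+1)}}.$$

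The first of these is the exponent predicted by spin-wave theory.

**Theorem 1.** *Fix $\gamma$, $0<z<1$ and $\epsilon>0$. For all sufficiently large $S$ and all even $N\ge S$:*

$$G(r)\ge\tfrac15S^2(1-z^2)\,r^{-(1+\epsilon)\eta_h},\qquad 1\le r\le N/2.$$

**Theorem 2.** *Let $\gamma=h=0$. For every $S$ and every $\eta<\eta_0$ there is a $C$, independent of $N$, with $G(r)\le Cr^{-\eta}$ for $1\le r\le N/2$.*

Summation over $r$ gives the main result.

**Corollary.** *Let $\gamma=0$, $0<z<1/\sqrt3$ and $0<\pi a<\sqrt{3/2}-(1-z^2)^{-1/2}$. For all sufficiently large $S$ there is a $c>0$ such that for all even $N\ge S$:*

$$\mathbf S_1(h,N)\ge c\,N^{a/S}\,\mathbf S_1(0,N).$$

TABLE I. Large-$S$ bounds on the decay exponent $\eta$ of the isotropic chain.

| $z$ | $0$ | $1/8$ | $1/4$ | $1/2$ |
|---|---|---|---|---|
| type of bound | lower | upper | upper | upper |
| $\pi S\eta$ | 1.225 | 1.008 | 1.033 | 1.155 |

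Theorem 1 establishes a Kosterlitz–Thouless phase. The closest rigorous results are the theorem of Fröhlich and Spencer [7] for classical rotators and its successors [8]. They use Fourier expansions, convexity or correlation inequalities, which do not seem to be available for (1.1). We use instead a multiscale argument with positive weights.

Section II treats zero field. Sections III and IV describe the world lines at finite field, and Section V removes the effect of their discreteness. Theorem 1 is proved in Section VI.

## II. THE TRANSVERSE STRUCTURE FACTOR AT ZERO FIELD

We use the complex rotations of McBryan and Spencer, in the operator form of Koma and Tasaki [9]. Constants in this section may depend on $S$.

We need the chessboard estimate [10]. Suppose that a Hamiltonian on the even ring has the form

$$\sum_xA(a_x)_x-\sum_{x,i}B_i(a_x)_xB_i(a_{x+1})_{x+1},$$

with real one-site matrices depending on parameters $a_x$. Then its lowest eigenvalue obeys $E(a_1,\dots,a_N)\ge N^{-1}\sum_xE(a_x,\dots,a_x)$. We apply this to:

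$$H(u,\varphi)=\sum_x\Big\{2u_xu_{x+1}\sum_{j=1,2}S_j(x)S_j(x+1)+\big[S_3(x)+S_3(x+1)+\varphi_x+\varphi_{x+1}\big]^2-2S_3(x)^2\Big\}.$$

Rotate the odd sites by $\pi$ about the 2-axis. The $B_i$ become multiples of $u_xS_1$, $iu_xS_2$ and $S_3+(-1)^x\varphi_x$, and a constant $(-1)^x\varphi_x$ drops out. Hence:

$$H(u,\varphi)\ge\sum_xe_N(u_x),\tag{2.1}$$

where $e_N(u)$ is the groundstate energy per site for constant $u$ and $\varphi=0$.

Next we show that for every $\rho>\frac43S(S+1)$:

$$e_N(u)\ge e_N(1)-\rho\,(u^2-1),\tag{2.2}$$

provided $u>1$ is close to 1 and $N$ is large. Let $c_j=-\langle S_j(0)S_j(1)\rangle$ in the uniform mixture of the groundstates at $u$. We have $c_1=c_2$, $c_1+c_2+c_3\le S(S+1)$ and $e_N(1)\le e_N(u)+4c_1(u^2-1)$. It therefore suffices to show $c_2-c_3\to0$.

Following Ref. 11, let $A_k$ and $B_k$ be the normalized Fourier transforms of $S_1(x)$ and $S_2(x)S_3(x+1)+S_3(x)S_2(x+1)$. The chessboard estimate, with $\varphi$ attached to $S_1$, bounds the susceptibility of $A_k$ for $|k|\le\pi/2$. The double commutator of $A_k$ with the Hamiltonian is $O(k^2+u^2-1)$. The Schwarz inequality for the spectral measure then gives $\langle\{A_k,A_k^\dagger\}\rangle\le C\sqrt{k^2+u^2-1}$. Moreover:

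$$|1+e^{ik}|^2(c_2-c_3)^2=|\langle[A_k,B_k^\dagger]\rangle|^2\le\langle\{A_k,A_k^\dagger\}\rangle\langle\{B_k,B_k^\dagger\}\rangle .$$

Since $\sum_k\langle\{B_k,B_k^\dagger\}\rangle\le CN$, we obtain:

$$(c_2-c_3)^2\,\frac1N\sum_{|k|\le\pi/2}(k^2+u^2-1)^{-1/2}\le C.$$

The average over $k$ diverges for $u\to1$, $N\to\infty$. This proves (2.2).

Now let $\phi_x(t)$, $t\ge0$, vanish for large $t$. Put $f_x=(\phi_{x-1}+2\phi_x+\phi_{x+1})/4$ and $V(t)=\exp\sum_xf_x(t)S_3(x)$. If $\psi$ is the groundstate and $E$ its energy, conjugation of $S_+(0)S_-(r)$ gives:

$$G(r)\le Ce^{-f_0(0)+f_r(0)}\,\|V(0)\psi\|\,\|V(0)^{-1}\psi\|.$$

The vector $V\psi$ evolves with the generator $\sum_x\dot f_xS_3(x)+V(H-E)V^{-1}$. In its Hermitian part the transverse couplings are multiplied by $\cosh(f_{x+1}-f_x)$. Let $u_x^2$ be the larger of these factors on the two bonds at $x$. By the Perron–Frobenius theorem, raising the factors to $u_xu_{x+1}$ can only lower the lowest eigenvalue. Equations (2.1) and (2.2), with $\varphi=\pm\dot\phi/8$, yield:

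$$\ln\|V(0)^{\pm1}\psi\|\le\int_0^\infty dt\sum_x\Big[\rho\,(u_x^2-1)+\tfrac1{16}\dot\phi_x^2\Big].$$

Choose $\phi_x(t)=\alpha[\Phi(x,t)-\Phi(x-r,t)]$, where $\Phi$ is the positive part of $\ln(r/4)-\ln\max\big(r_0,\sqrt{x^2+8\rho t^2}\big)$. A large fixed $r_0$ keeps all $u_x$ close to 1. The integral equals $\pi\sqrt{\rho/8}\,\alpha^2\ln r+O(1)$, while $f_0(0)-f_r(0)=2\alpha\ln r+O(1)$. For $\alpha=\sqrt2/(\pi\sqrt\rho)$ we get $G(r)\le Cr^{-\alpha}$. Bounded $r$ is absorbed in $C$. Taking $\rho$ close to $\frac43S(S+1)$ proves Theorem 2.

## III. LOCAL FLUCTUATIONS AT FINITE FIELD

From now on $0<z<1$, $S$ is large, and $C,c$ denote positive constants depending only on $\gamma$ and $z$. We rotate the odd sites by $\pi$ about the 3-axis. The groundstate $\psi$ can then be taken nonnegative, and $G(r)=\langle S_\pm(r)S_\mp(0)\rangle$. After a shift of the energy, $H=\sum_xq_x$ with:

$$q_x=\sum_{j=1,2}[S_j(x)-S_j(x+1)]^2+\tfrac{1+\Delta}2[S_3(x)+S_3(x+1)-2Sz]^2+\tfrac{1-\Delta}2[S_3(x)-S_3(x+1)]^2.$$

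Let $S^2q(\Omega,\Omega')$ be the same expression for classical spins $S\Omega,S\Omega'$. Both $|\Omega_3+\Omega_3'-2z|$ and $|\Omega_3^2-\Omega_3'^2|$ are at most $C\sqrt q$. Since $z>0$, it follows that:

$$|\Omega_3-z|+\big|\Omega_1\Omega_1'+\Omega_2\Omega_2'-(1-z^2)\big|\le C\sqrt q.$$

This is where the isotropic chain needs the field.

The upper and lower coherent-state symbols of quadratic spin polynomials differ from their classical values by $O(S)$ [12]. Hence, for $|\vartheta|\le1$:

$$[S_3(x)-Sz]^2\le C(q_x+S),\qquad \vartheta\Big[\sum_{j=1,2}S_j(x)S_j(x+1)-S^2(1-z^2)\Big]\le q_x+C\vartheta^2S^2+CS.\tag{3.1}$$

To *measure* a spin will mean to perform the coherent-state measurement and leave the spin in the observed state $\Omega$. This changes the mean energy of an adjacent bond $q_x$ by $O(S)$. The mean of $S^2(\Omega_3-z)^2$ is at most $C(\langle q_x\rangle+S)$.

**Lemma 1.** *Let $E$ be the groundstate energy and $N\ge S$. For every set $A$ of bonds, $H-\sum_{x\in A}q_x\ge E-CS|A|$.*

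*Proof.* Let $a_i$ be the energy of the first $i$ bonds in a groundstate of the open chain with $m$ sites. A product of coherent states gives $a_{m-1}\le CSm$.

For $i\le m-2$, measure spin $i+1$ and replace the first $i$ spins by coherent states with $\Omega_3=z$ and the observed azimuth. The energy cannot decrease, so $a_i\le C(a_{i+1}-a_i)+CSi$. Thus $a_i\le\vartheta a_{i+1}+CSi$ with a fixed $\vartheta<1$, and iteration gives $a_1\le CS$. The same bound holds for the last bond.

Removing $A$ leaves $|A|$ open chains. Take the product of their groundstates, using a coherent state with $\Omega_3=z$ for a single site, and measure all end spins. Rotate the chains about the 3-axis until the azimuths agree at all junctions but one, where a mismatch $\Theta\in[0,2\pi)$ remains.

Replace $\Theta$ by $\Theta-2\pi$ with probability $\Theta/2\pi$, so that its conditional mean vanishes, and spread it evenly over the $N$ bonds. On average the twist costs $O(S^2/N)=O(S)$, and each junction costs $O(S)$. The resulting trial state proves the lemma. ∎

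We now count imaginary time in units of $1/S$ and expand $\langle\psi|e^{-2T(H-E)/S}|\psi\rangle=1$ in the hopping terms. This gives a probability measure on paths $s_x(t)$, $|t|\le T$, of the eigenvalues of $S_3(x)$.

The *cell* $v=(x,j)$ is the bond $(x,x+1)$ during the time interval $[j,j+1)$. It contains $n_v^+$ jumps to the right and $n_v^-$ jumps to the left. For each cell and direction we draw an infinite sequence of independent uniform times and use the first $n_v^\pm$ as the jump times. Apart from a factor depending only on $s(\pm T)$, the weight of a path is $\prod_vw_v$, with:

$$w_v=\frac1{n_v^+!\,n_v^-!}\prod_{\text{jumps in }v}\frac{\text{matrix element}}S\;\exp\Big[-\frac1S\int_j^{j+1}U(s_x,s_{x+1})\,dt\Big],$$

where $U(s,s')=2\Delta ss'-h(s+s')$. We regard $w_v$ as a function of $s_x(j)$, $s_{x+1}(j)$ and the jumps in the cells $(x-1,j),(x,j),(x+1,j)$. It is zero if a jump number is negative or a spin leaves $[-S,S]$.

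Put $\lambda=S(1-z^2)$ and $\sigma=S^{0.51}$, and measure $t\in[0,1]$ from the start of the cell. A cell is *typical* if none of the following occurs.

(a) $|s_x(t)-Sz|\ge\sigma$ throughout the cell.

(b) For one direction, the number of jumps in some subinterval of length $\zeta$ differs from $\lambda\zeta$ by more than $\sigma\sqrt{\zeta+S^{-1/8}}$.

(c) For one direction and some $|k|\le S^{0.52}$, the $|k|$ times added or removed by $n_v^\pm\to n_v^\pm+k$ have a counting function that differs somewhere from $|k|t$ by more than $S^{0.27}$.

**Lemma 2.** *Any $m$ given cells are all atypical with probability at most $\exp(-cmS^{0.02})$.*

*Proof.* Consider perturbations $V_x(t)$ on a set $A(t)$ of bonds, with Hermitian parts at most $q_x+c_x(t)$. By Lemma 1, the propagator of $H-E-\sum_xV_x(t)$ has norm at most

$$\exp\Big\{S^{-1}\int dt\sum_{x\in A(t)}[c_x(t)+CS]\Big\}.$$

This bounds joint exponential moments of the path measure.

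For (a), take $V_x=c[S_3(x)-Sz]^2$ and use (3.1). Markov's inequality gives a factor $\exp(C-c\sigma^2/S)$ for the cell.

If (b) occurs, half of that deviation occurs on an interval with endpoints in $\mathbb Z/2S$. On this interval multiply the relevant hopping term by $e^\vartheta$, with $\vartheta=\pm c\sigma/(S\sqrt{\zeta+S^{-1/8}})$. By (3.1), the centered jump number contributes at most $C\vartheta^2S\zeta+C$ to the logarithm of the moment. For small $c$ we again get a factor $\exp(C-c'\sigma^2/S)$.

Given the path, the events (c) are independent. Suppose that (b) does not occur. Added times are independent and uniform. Removed times are a sample without replacement from a set whose distribution function is within $C\sigma/S$ of the uniform one. Hoeffding's inequality [13], applied at the points of $\mathbb Z/2S$, bounds the probability of (c) by $\exp(-cS^{0.02})$.

It remains to sum over the polynomially many choices made in each cell. ∎

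## IV. THE WORLD-LINE WEIGHTS AT LARGE SPIN

Near a typical path the weights are almost Gaussian.

**Lemma 3.** *Let $v=(x,j)$ and $(x\pm1,j)$ be typical. Change $s_x(j)$, $s_{x+1}(j)$ and the six jump numbers by $O(\sigma)$. Then $\ln w_v$ changes by $\mathcal B-\mathcal Q_v+O(S^{-0.04})$, where $\mathcal B$ is linear in the changes with coefficients $O(\sigma/S)$, and*

$$\lambda\mathcal Q_v=\frac{k_+^2+k_-^2}2+\int_0^1dt\,\Big[z(k_++k_-)(y+y')+(1+z^2)(y^2+y'^2)+2\Delta(1-z^2)yy'\Big].\tag{4.1}$$

*Here $k_\pm$ are the changes of $n_v^\pm$. The affine functions $y(t),y'(t)$ agree with the changes of $s_x,s_{x+1}$ at both ends of the cell.*

*Proof.* Since (a) and (b) do not occur, both spins stay within $C\sigma$ of $Sz$. Put $l(s)=\frac12\ln(S^2-s^2)$, so that $l'(Sz)=-z/\lambda$ and $l''(Sz)=-(1+z^2)/\lambda^2$. Replacing each matrix element by $\exp[l(s_x)+l(s_{x+1})]$ alters the change of $\ln w_v$ by $O(\sigma/S)$.

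Call $f$ *slow* if it varies by $O(\sigma/S)$ over the cell, and by $O(S^{-1/16}\sigma/S)$ over every interval of length $S^{-1/8}$. Approximate a slow $f$ by a step function with $O(S^{1/8})$ steps. Since (c) does not occur, the sum of $f$ over $|k|$ added or removed times is:

$$|k|\int_0^1f\,dt+O\big(S^{1/8+0.27-0.49}+S^{0.51-0.49-1/16}\big).\tag{4.2}$$

There are four contributions.

1. The factorials give $-k_\pm\ln n_v^\pm-k_\pm^2/2\lambda+O(S^{-0.47})$.

2. The added or removed matrix elements, evaluated on the old path, give a linear term by (4.2), because $l(s_x(t))$ is slow. Together with the factorials its coefficient is $\ln[S(1-z^2)/\lambda]+O(\sigma/S)=O(\sigma/S)$.

3. The first-order effect of changing $s_x(t)$ is the integral of this change against $dM=l'(s_x)\,dn-S^{-1}\partial_1U\,dt$, where $dn$ counts the old jumps. Take $M(0)=0$. Since $2\lambda l'(Sz)=S^{-1}\partial_1U(Sz,Sz)=-2z$, the function $M$ is slow. A jump added at time $t$ contributes $\pm[M(1)-M(t)]$, so (4.2) again gives a linear term. The same holds for $s_{x+1}$.

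4. In the second-order terms we replace the changes of the spins by $y,y'$, the jump measures by their uniform averages, and $l',l''$ by their values at $Sz$. The errors, and the third-order terms, are $O(\sigma S^{0.27}/S+\sigma^3/S^2)$.

The quadratic terms add up to (4.1). ∎

We identify the cells with the points $(x,j)$ of a square grid on the cylinder and use the maximum norm for distances. Define an edge field $g$ as follows:

- on the edge from $(x,j)$ to $(x-1,j)$, put $g_e=s_x(j)$;
- on the edge from $(x,j)$ to $(x,j+1)$, put $g_e=n_v^+-n_v^-$.

Spin conservation says that $g$ has zero circulation around every plaquette. Let $\iota$ equal 1 on the edges from $(x,-1)$ to $(x,0)$ with $0\le x<r$, and 0 elsewhere. The paths contributing to $\langle S_\pm(r)S_\mp(0)\rangle$ are those for which $g\pm\iota$ has zero circulation. We call the two plaquettes at the ends of $\iota$ the *cores*.

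If $g$ were real-valued, we could create the cores by adding a slowly varying field. To get close to this situation we add noise; a related use of noisy observations appears in Ref. 14. Introduce independent uniform variables $\theta_v,\theta_v'\in[0,1)$, and independent variables $\nu_e$ with density

$$\kappa(\nu)\propto(\sigma^2-\nu^2)^{200},\qquad|\nu|<\sigma.$$

The *environment* consists of the sequences of times and the variables:

$$Y_e=g_e+(\nabla\theta)_e-\nu_e,\qquad Y_v'=n_v^-+\theta_v'+\tfrac12\nu_{e_1}+2z\nu_{e_2},$$

where $e_1$ and $e_2$ are the vertical and horizontal edges starting at $v$.

A *shift* is a pair $(\tau,A)$ of real functions on points and edges, vanishing in the rows $j=\pm T$, such that $A-\nabla\tau$ is integer-valued. It fixes the environment and acts by:

$$\theta\to\theta+\tau\ \ (\mathrm{mod}\ 1),\qquad\nu\to\nu+A,\qquad g\to g+(A-\nabla\tau)+\nabla\lfloor\theta+\tau\rfloor.$$

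The shifts form an abelian group. They preserve the reference measure, which is counting measure for $g$ and Lebesgue measure for $\theta,\nu,Y'$ and the times.

Up to $O(1)$, a shift changes the spin at $v$ by $A_{e_2}$, and $n_v^\pm$ by $\pm A_{e_1}/2-2zA_{e_2}$. Inserting these expressions into (4.1) defines a quadratic form $\mathcal Q_v(A)$. It has coefficients $O(1/S)$ and involves only edges within distance 2 of $v$. If $A$ equals $a$ on these horizontal edges and $b$ on the vertical ones, then:

$$\mathcal Q_v(A)=\frac{2(1+\Delta)}S\,a^2+\frac{b^2}{4\lambda}.\tag{4.3}$$

Given the environment, call $v=(x,j)$ *regular* if there is an affine function $b_v$ of the $\nu_e$ within distance 2 such that:

$$0\le\ln w_v-b_v(\nu)+\mathcal Q_v(\nu)\le S^{-0.03},\qquad|s_x(j)-Sz|\le S^{0.52},$$

for all compatible $\theta$ and $|\nu_e|<\sigma$. Put $\chi_v=1$ for regular cells, and $\chi_v=b_v=0$ otherwise. On the support of $\kappa$ we then have $w_v=e^{b_v-\mathcal Q_v}(\chi_v+f_v)$ with $f_v\ge0$.

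Expand the product over cells, and call $v$ a *seed* if $f_v$ is chosen. For each set $\mathcal P$ of seeds the weight takes the form $F\cdot K$, with:

$$K=\prod_e\kappa(\nu_e)\prod_ve^{b_v(\nu)-\mathcal Q_v(\nu)}.$$

Declare the edges within distance 2 of a seed *frozen*. Then $F\ge0$ has the following property:

$$F\text{ is invariant under every shift with }A=0\text{ on the frozen edges and }\tau\in\mathbb Z\text{ on }\mathcal P.\tag{4.4}$$

Indeed, such a shift leaves $\theta$ and $\nu$ unchanged near every seed.

By Lemma 3, a cell is regular whenever it and its two horizontal neighbors are typical. Given all the variables, regular cells become seeds independently, with probability at most $S^{-0.03}$. The path is independent of $\nu$. Hence Lemma 2 gives, for cells at mutual distance greater than 2:

$$\mathbb P(v_1,\dots,v_m\text{ are seeds}\mid\nu)\le S^{-0.02m}.\tag{4.5}$$

Here and below, probabilities refer to the sector without cores.

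## V. MULTISCALE ANALYSIS OF THE SEEDS

Property (4.4) shows that discreteness survives only at the seeds. We remove them by random moves that preserve the total weight, separately in the sectors with and without cores. After each history of outcomes the weight will again have the form $FK$, with (4.4) valid for the current seeds and frozen edges.

Let $\mathcal I\subset\mathcal P$. Suppose that $\tau$ equals 1 on $\mathcal I$, vanishes on $\mathcal P\setminus\mathcal I$, and has $\nabla\tau=0$ on the frozen edges. Let $B$ be a square containing all points within distance 5 of the support of $\tau$. Write $\mathcal T_t$ for the shift $(t\tau,t\nabla\tau)$, and put $\underline K=\min_{|t|\le1}K\circ\mathcal T_t$.

An *attempt* consists in choosing $t$ uniformly in $[0,1]$. With probability $(\underline K\circ\mathcal T_t)/K\le1$ it succeeds, and we apply $\mathcal T_t$. Otherwise it fails, and nothing is moved. In either case all edges of $B$ are then frozen. After a success we also delete $\mathcal I$ from $\mathcal P$.

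Let $d_e=\sigma-|\nu_e|$ and

$$Q=\sum_e(\nabla\tau)_e^2\,(d_e^{-2}+S^{-1}).$$

A failure is *calm* if $Q\le C_1/S$, with $C_1$ fixed below. The history records which of the three outcomes occurred.

**Lemma 4.** *An attempt preserves (4.4). Given the history, a calm failure has probability at most $C/\sqrt S$.*

*Proof.* The weights after success and failure are, respectively:

$$\bar F\,\underline K\quad\text{with}\quad\bar F=\int_0^1F\circ\mathcal T_{-t}\,dt,\qquad\text{and}\qquad F\Big(K-\int_0^1\underline K\circ\mathcal T_t\,dt\Big).$$

The ratios $(K\circ\mathcal T_t)/K$ and the quantity $Q$ depend only on the environment and on $\nu$ inside $B$. This proves (4.4) after either kind of failure.

By (4.4), $F\circ\mathcal T_t$ has period 1 in $t$, so $\bar F$ is invariant under every $\mathcal T_t$. Consider a shift $(\tau',A')$ allowed after a success. Since $A'=0$ on $B$, we have $\tau'\equiv t_0\pmod1$ on $B$ for some $t_0$. The shift is therefore $\mathcal T_{t_0}$ times a shift that was allowed before. Both leave $\bar F$ invariant, which proves (4.4) after a success.

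For $t^2Q\le1/4$, Taylor's formula gives $\ln[(K\circ\mathcal T_t)/K]=tX+O(t^2Q)$, with $X$ independent of $t$. For integer $k$, the invariance of $F$ gives $\mathbb E[(K\circ\mathcal T_k)/K\mid\text{history}]\le1$. Taking $k=\pm\lfloor\frac12\sqrt{S/C_1}\rfloor$, we find:

$$\mathbb E\big[e^{|kX|}\,;\,Q\le C_1/S\mid\text{history}\big]\le C.$$

On this event the failure probability is at most $1-\min_{|t|\le2}(K\circ\mathcal T_t)/K\le2|X|+CQ$. The mean of this bound is $O(S^{-1/2})$. ∎

We order the attempts by the island construction of Gács [15]. Fix a large integer $L_0$ and put:

$$L_{i+1}=\lceil L_i^{3/2}\rceil,\qquad D_i=\lceil L_i^{5/4}\rceil.$$

Let $I$ be the least index with $L_I^4\ge r$, and take $T=10(r+L_{I+1})$. We run the stages $i=0,\dots,I-1$. If there are any, all their squares are much smaller than the ring.

Let $\mathcal P_i$ be the set of seeds at the start of stage $i$. A seed is *isolated* if no other seed lies at a distance in $(10L_i,L_{i+1}]$. Its *island* consists of the seeds within distance $10L_i$. Choose one isolated seed of each island as its center. Distinct centers are more than $L_{i+1}$ apart.

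For each island we make attempts on growing squares about the center, stopping at the first success. The squares have radius $R_m+5\le D_i$, where $R_m=10\cdot4^mL_i$ and $m=1,\dots,m_i$, with $m_i\ge c\ln L_i$. The last square used is called a *square of level $i$*. Islands within distance $D_i$ of the rows $j=\pm T$ are left untreated.

To construct the functions $\tau$, let $\mathrm{dist}_i$ be the path distance in which edges inside squares of level less than $i$ have length 0, and all others have length 1.

**Lemma 5.** *If $L_0$ is large, then $\mathrm{dist}_i(v,w)\ge\frac12|v-w|-\frac14L_i$.*

*Proof.* We prove $\mathrm{dist}_i\ge\beta_i|v-w|-\gamma_i$ by induction, starting from $\beta_0=1$, $\gamma_0=0$. Given a path, skip from its first visit to a square of level $i$ to its last visit to that square, and repeat. If $k$ squares are skipped, $k+1$ pieces remain. Let $\Sigma$ be the sum of the distances between the endpoints of the pieces. Then:

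$$\Sigma\ge|v-w|-2kD_i,\qquad\Sigma\ge(k-1)L_{i+1}/2.$$

The length of the path at level $i+1$ is at least $\beta_i\Sigma-(k+1)\gamma_i$. Eliminating $k$ gives the next step, with:

$$\beta_{i+1}=\frac{\beta_i-2\gamma_i/L_{i+1}}{1+4D_i/L_{i+1}},\qquad\gamma_{i+1}=2\gamma_i+2D_i.$$

Thus $\gamma_{i+1}\le4D_i$ and $\beta_{i+1}\ge\beta_i-CL_i^{-1/4}$, which proves the claim. ∎

For a center $v_0$ and an integer $R\ge4L_i$, define the *tent*:

$$\tau(v)=\min\Big\{1,\ \frac8R\,\mathrm{dist}_i\big(v,\{w:|w-v_0|\ge R\}\big)\Big\}.\tag{5.1}$$

It equals 1 up to radius $R/2$ and vanishes from radius $R$ on. It satisfies $|\nabla\tau|\le8/R$ and is constant on each square of lower level.

We use (5.1) with $R=R_m$. The island, its initially frozen edges and its earlier squares of this stage lie where $\tau=1$. The frozen edges of previously deleted seeds lie in squares of lower level or far away. All other seeds and squares of level $i$ lie outside $B$. Hence every attempt is admissible.

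**Lemma 6.** *Let $L_0$ be large, and then $S$ large. If $i\le I$ and $v$ is more than $10L_I$ away from the rows $j=\pm T$, then $\mathbb P(v\in\mathcal P_i)\le L_i^{-20}$.*

*Proof.* A move changes $\nu$ only on edges that are frozen afterwards. On unfrozen edges, therefore, the variables $Z_e=(\sigma/d_e)^2$ keep their initial values. These are independent, and have a law independent of $S$ with 100 finite moments.

Let $\mathcal L(v,i)$ be the event that, for some $m\le m_i$, the initial $Z_e$ within distance $2R_m$ of $v$ sum to more than $C_0R_m^2$. For a suitable $C_0$, the 64th central moment gives $\mathbb P(\mathcal L(v,i))\le L_i^{-62}$. We fix $C_1$ so that, outside this event, every failure for the island of $v$ is calm.

If $v\in\mathcal P_{i+1}$, one of the following holds.

(i) Both $v$ and some $v'$ with $10L_i<|v-v'|\le L_{i+1}$ belong to $\mathcal P_i$.

(ii) The seed $v\in\mathcal P_i$ is isolated, and all $m_i$ attempts for its island are calm failures.

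(iii) The event $\mathcal L(v,i)$ occurs.

Repeating this down to stage 0 gives a tree whose leaves are initial seeds or events $\mathcal L$. By induction, the tree of $(v,i)$ involves only points within distance $2L_i$ of $v$. The two branches in (i) thus concern separated regions and different attempts.

For a given tree we have two bounds. By (4.5) and independence, the leaves occur with probability at most a product of factors $S^{-0.02}$ and $L_i^{-62}$. By Lemma 4, applied successively, the events (ii) occur with probability at most a product of factors $(C/\sqrt S)^{m_i}\le L_i^{-22}$. The probability of the whole tree is at most the geometric mean of these bounds.

The sum of these geometric means over all trees is bounded by $p_i$, where:

$$p_0=S^{-0.01},\qquad p_{i+1}=9L_{i+1}^2p_i^2+L_i^{-11}p_i+L_i^{-31}.$$

Induction gives $p_i\le L_i^{-20}$. ∎

## VI. THE TRANSVERSE STRUCTURE FACTOR AT CRITICAL MOMENTUM

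Let $\mathcal G$ be the set of histories with the following two properties.

- For each $i\le I$, no point of $\mathcal P_i$ lies within $L_{i+1}$ of a core.
- No point of $\mathcal P_I$ lies within $r+10$ of the segment joining the cores.

By Lemma 6 and $r\le L_I^4$, we have $\mathbb P(\mathcal G)\ge0.9$ for large $L_0$. For each history in $\mathcal G$ we construct a shift that creates the cores.

Use the coordinate $\xi=x+\mathrm i\,j\sqrt{8(1+\Delta)(1-z^2)}$, in which (4.3) is isotropic. Let $\xi_1,\xi_2$ be the centers of the left and right cores, and put:

$$\tau^0=\frac\omega{2\pi}\arg\frac{\xi-\xi_2}{\xi-\xi_1},\qquad A^0=\nabla\tau^0-\iota.$$

Here $\omega$ is a smooth cutoff, equal to 1 within $r/8$ of the segment and to 0 beyond $r/4$. Its support fits on the ring because $r\le N/2$. For $r\le10$ we simply take $\tau^0=0$.

The jump of the argument cancels $\iota$. If $r_e$ is 1 plus the distance from $e$ to the nearer core, then $|A_e^0|\le C/r_e$, and neighboring parallel edges differ by $O(r_e^{-2})$. Each core contributes $(\ln r)/2\pi+O(1)$ to the Dirichlet integral in the $\xi$-plane. Thus (4.3) gives:

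$$\sum_v\mathcal Q_v(A^0)=\frac{2(1+\Delta)}{S\sqrt{8(1+\Delta)(1-z^2)}}\,\frac{\ln r}\pi+O(1/S)=\eta_h\ln r+O(1/S).\tag{6.1}$$

We must make this field vanish on the frozen edges. Treat the levels $i=0,\dots,I-1$ in increasing order. For each square of level $i$ that meets the support of the current field $A$, call the concentric square of radius $2D_i$ its *zone*.

A zone contains no core, so $A=\nabla\phi$ there, with $\phi=0$ at the center. Let $\tau'$ be the tent (5.1) with $R=2D_i$, and replace $(\tau,A)$ by $(\tau-\tau'\phi,\,A-\nabla(\tau'\phi))$. Inside the zone the new field is $\nabla[(1-\tau')\phi]$. It vanishes on the square of level $i$, and it still vanishes on all squares of lower level.

Zones of the same level are disjoint, and $r_e$ varies by a bounded factor on each. Every level therefore increases the bound on $r_e|A_e|$ by at most a constant factor. The final field satisfies $|A_e|\le\Gamma_e/r_e$. Here $\Gamma_e=C^{i+2}$ if $i$ is the highest level of a zone within distance 5 of $e$, and $\Gamma_e=C$ if there is no such zone. The supports of $\tau$ and $A$ stay within distance $r/2+1$ of the segment, away from the remaining seeds.

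The squares of radius $L_{i+1}/4$ about the centers of level $i$ are disjoint, and $r_e$ varies by a bounded factor on each of them. The zones occupy a fraction $O(L_i^{-1/2})$ of these squares. Hence:

$$\sum_{e\text{ near a zone}}\frac{\Gamma_e^4}{r_e^2}\le C\sum_iC^{4i}L_i^{-1/2}\,\ln2r=\epsilon_1\ln2r,\tag{6.2}$$

where $\epsilon_1\to0$ as $L_0\to\infty$. With (6.1) this gives:

$$\sum_v\mathcal Q_v(A)\le\eta_h\ln r+\frac CS(1+\epsilon_1\ln2r).\tag{6.3}$$

The shifts $\pm(\tau,A)$ map the sector without cores onto the two sectors with cores. By (4.4) they leave $F$ invariant. On $\mathcal G$ the cells $(0,0)$ and $(r,0)$ are regular, so the matrix element of the two inserted spin operators is at least $\frac12S^2(1-z^2)$.

Both sectors give $G(r)$. We average them and use the arithmetic–geometric mean inequality, as in Pfister's form of the Mermin–Wagner argument [16]. The linear terms $b_v$ cancel, and we obtain:

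$$G(r)\ge\frac{S^2(1-z^2)}2\;\mathbb E\Big[\,1_{\mathcal G}\;e^{-\sum_v\mathcal Q_v(A)}\prod_e\frac{\sqrt{\kappa(\nu_e+A_e)\kappa(\nu_e-A_e)}}{\kappa(\nu_e)}\Big].\tag{6.4}$$

It remains to bound the last product. Edges with $A_e\neq0$ are unfrozen, so they carry the initial $\nu_e$. A zone of level $i$ has $r_e\ge L_{i+1}/2$, and therefore $|A_e|\le Cr_e^{-1/2}$ everywhere. Since $\mathbb P(d_e<t)\le C(t/\sigma)^{201}$, a union bound gives $|A_e|\le d_e/2$ for all $e$, outside an event of probability 0.1. By Markov's inequality we also have, with probability at least 0.9:

$$\sum_{r_e\le2r+10}Z_e^2/r_e^2\le C\ln2r.$$

On the intersection of these two events with $\mathcal G$, Taylor's formula, the Schwarz inequality and (6.2) show that the product in (6.4) is at least:

$$\exp\Big(-\frac C{\sigma^2}\sum_{A_e\ne0}\frac{\Gamma_e^2Z_e}{r_e^2}\Big)\ge\exp\big(-CS^{-1.02}\ln2r\big).$$

The intersection has probability greater than $1/2$. Inserting (6.3), we arrive at:

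$$G(r)\ge\tfrac14S^2(1-z^2)\,e^{-C/S}\,r^{-\eta_h}\,(2r)^{-C\epsilon_1/S-CS^{-1.02}}.$$

Choose $L_0$ large, and then $S$ large. Neither choice depends on $r$ or $N$. This proves Theorem 1.

Theorem 1 gives $\mathbf S_1(h,N)\ge cN^{1-(1+\epsilon)\eta_h}$. For $\gamma=0$, Theorem 2 gives $\mathbf S_1(0,N)\le CN^{1-\eta}$ for every $\eta<\eta_0$. Since

$$\pi S(\eta_0-\eta_h)\longrightarrow\sqrt{3/2}-(1-z^2)^{-1/2}\qquad(S\to\infty),$$

the Corollary follows.

## VII. CONCLUSIONS

For the XXZ ring with large spin we have established the following.

1. At every fixed fraction $0<z<1$ of the saturation field, the transverse structure factor at $p=\pi$ **diverges** as a power of $N$. The decay exponent of the correlator is at most the spin-wave value, to leading order in $1/S$. No commensurability condition on the magnetization is needed.

2. At zero field the exponent of the isotropic chain is at least $\sqrt{3/2}$ times the weak-field spin-wave value, again to leading order. The factor arises because in one dimension the exchange energy is shared equally by the three spin components.

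3. A weak field therefore **strengthens** the transverse antiferromagnetic order of the isotropic chain, by a factor of at least $cN^{a/S}$. This holds for integer and half-odd spin alike.

The same conclusions hold for the spin-$1/2$ chain in which every site is replaced by $2S$ spins, each coupled equally to all spins of the two neighboring groups. By the Perron–Frobenius theorem its groundstates have maximal spin in every group.

The proof does not reach small $S$, in particular the nearest-neighbor spin-$1/2$ chain of Ref. 1. The required size of $S$ depends on $z$, and we have not proved a matching upper bound on $G$ in the field. The restriction $z<1/\sqrt3$ comes only from Theorem 2, and Haldane's picture [5] suggests that it is unnecessary.
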